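\documentclass{amsart}
\usepackage{amssymb}

\def\FT{\mathbb{F}}
\def\bbC{\mathbb{C}}
\def\AA{{\mathcal A}}
\def\HH{{\mathcal H}}
\def\KK{{\mathcal K}}
\def\LL{{\mathcal L}}
\def\TT{{\mathcal T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ex}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremBC}{Bordenave--Collins Theorem}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[Strong limits of representations of free groups]{Strong limits of finite dimensional representations of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A representation of a free group that weakly contains the regular one is shown to be a strong limit of finite dimensional representations exactly when a certain ideal of its $C^*$-algebra is MF. For representations that absorb tensor products, the only obstruction to approximation by permutation representations is complex conjugation. In particular, all the exotic norms $C^*_{\ell^p}$ of Brown and Guentner are strong limits of Schreier graphs of large girth. Applications are given to the semigroup $\Ext$ and to eigenvalues of graph coverings.
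\end{abstract}

\maketitle

\section{Introduction}

Unitary representations $\rho_n$ of a discrete group converge \emph{strongly} to $\pi$ if $\|\rho_n(z)\|\to\|\pi(z)\|$ for every $z$ in the group algebra. This notion has become a basic tool in operator algebras and spectral geometry since Haagerup and Thorbj{\o}rnsen~\cite{HT} proved that the regular representation $\lambda$ of a free group $\FT$ is a strong limit of finite dimensional ones. Haar distributed unitaries have the same limit~\cite{CM}, and so do random permutations, once the constant functions are removed~\cite{BC}. A survey of the subject is~\cite{Ma2}.

The problem considered here is to find the other limits. At the opposite end from $\lambda$, the universal representation is a strong limit~\cite{Ch}, even of representations with finite image~\cite{LS}. In between lie the exotic completions of the group algebra. The best known are the algebras $C^*_{\ell^p}(\FT)$, $2<p<\infty$, of Brown and Guentner~\cite{BG}, whose norms are pairwise distinct~\cite{O}. The known facts about their finite dimensional approximation are negative: they are neither exact nor quasidiagonal, and they fail the local lifting property~\cite{RW}. As far as we know, it has remained open whether they are strong limits at all.

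Some intermediate limits of unitary matrices are provided by Austin's large deviations principle~\cite{Au}, which covers the representations of finite zeroth-order entropy. For permutations, the problem has been studied one operator at a time, in connection with questions of Sarnak. The possible limits of the top eigenvalues of regular graphs are found in~\cite{AW,DM}, and those of the first Laplace eigenvalue of arithmetic surfaces in~\cite{Ma1}.

We obtain two results. The first characterizes the strong limits of asymptotically free unitary matrices. A representation $\pi$ that weakly contains $\lambda$ is such a limit if and only if the kernel of $C^*_\pi(\FT)\to C^*_\lambda(\FT)$ is an MF algebra; the way this ideal sits in $C^*_\pi(\FT)$ plays no role. The second, which is the main one, concerns the representations $\pi$ that weakly contain $\pi\otimes\sigma$ for every $\sigma$. Such a representation is a strong limit of permutation representations if and only if it is weakly equivalent to its conjugate. This applies to every $C^*_{\ell^p}(\FT)$. Thus a single sequence of finite graphs realizes the exotic norms of all elements of the group algebra at once. The case $p=2$ is the existence statement contained in~\cite{BC}.

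Both proofs pass through the quasi-multiplicative positive definite functions of Haagerup~\cite{Ha} and Bo\.zejko~\cite{Bo}. We first approximate $\pi$ by the representations attached to such functions. Gaussian second quantization turns these into finite Markov chains, and the chains are realized by random permutations with prescribed transition numbers. The random model is analysed by the polynomial method of Chen, Garza-Vargas, Tropp and van Handel~\cite{CGTH}.

The first of these steps is close to the homotopy invariance of quasidiagonality, due to Voiculescu~\cite{V}, and of the MF property, due to Shulman~\cite{Sh}. Indeed, the bare fact that $C^*_{\ell^p}(\FT)$ is MF can also be deduced by combining~\cite{Sh} with~\cite{HT} and the deformation of Pytlik and Szwarc~\cite{PS}. That argument produces no permutations.

Section~\ref{se:prelim} collects preliminary facts. In Section~\ref{se:contr} we attach a representation to a family of contractions and prove the basic approximation result, from which the unitary limits are obtained in Section~\ref{se:unitary}. Section~\ref{se:random} deals with the random model. The main theorem is proved in Section~\ref{se:main}, and Section~\ref{se:appl} contains two applications.

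\section{Preliminaries}\label{se:prelim}

\subsection{Representations}

Throughout, $\FT$ is the free group on a set $\AA$ of $r$ generators, $2\le r<\infty$, and $e$ is its unit. The elements of $\AA\cup\AA^{-1}$ are called \emph{letters}, and $B_L$ is the set of words of length at most $L$. For $z=\sum z(g)g\in\bbC[\FT]$ we put $\tau(z)=z(e)$.

Representations are unitary and nonzero. The $C^*$-algebra generated by $\pi(\FT)$ is $C^*_\pi$. We write $\sigma\prec\pi$ (\emph{weak containment}) if $\|\sigma(z)\|\le\|\pi(z)\|$ for all $z\in\bbC[\FT]$. This relation is preserved when both sides are tensored with a fixed representation. Up to weak equivalence, all representations may be taken on separable spaces. We fix a representation $\omega$ that weakly contains all the others. By Fell's absorption principle, $\lambda\otimes\sigma$ is always a multiple of $\lambda$. If $\lambda\prec\pi$, we define
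\[
J_\pi=\ker(C^*_\pi\to C^*_\lambda).
\]

Strong convergence can be tested on the countable set of elements with coefficients in $\mathbb{Q}+i\mathbb{Q}$, so diagonal arguments are available. It implies the convergence of the norms also for $z\in M_k(\bbC[\FT])$, because injective $*$-homomorphisms are completely isometric. Note also that
\begin{equation}\label{eq:group}
\begin{gathered}
\text{if }\limsup_n\|\rho_n(z)\|=\|\pi(z)\|\text{ for all }z,\\
\text{then }\rho_n\oplus\dots\oplus\rho_{k_n}\to\pi\text{ strongly,}
\end{gathered}
\end{equation}
provided $k_n$ grows fast enough.

We call $\pi$ a \emph{unitary limit} if it is a strong limit of finite dimensional representations. A separable $C^*$-algebra is \emph{MF}~\cite{BK} if it embeds into $\prod M_{d_n}/\bigoplus M_{d_n}$ for some integers $d_n$. The next lemma is standard.

\begin{lemma}\label{le:MF}
$\pi$ is a unitary limit if and only if $C^*_\pi$ is MF.
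\end{lemma}

\begin{proof}
A strongly convergent sequence defines an embedding. Conversely, an embedding can be made unital by lifting the image of the unit to a sequence of projections. The images of the generators then lift to sequences of unitaries. These define representations of $\FT$, to which we apply~\eqref{eq:group}.
\end{proof}

\subsection{Permutations}

If $\FT$ acts on a finite set $X$, we denote by $\rho_X$ the representation on the space $\ell^2_0(X)$ of functions with zero sum. A sequence of actions on sets $X_n$ has \emph{large girth} if each $w\ne e$ acts without fixed points on $X_n$ for all large $n$. We call $\pi$ a \emph{permutation limit} if $\rho_{X_n}\to\pi$ strongly for some sequence of transitive actions of large girth. Both the unitary limits and the permutation limits form classes closed under strong convergence.

The fundamental example comes from~\cite{BC}.

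\begin{theoremBC}
Let the generators of\/ $\FT$ act on $Z_n=\{1,\dots,n\}$ by independent uniform permutations. Then $\|\rho_{Z_n}(z)\|\to\|\lambda(z)\|$ in probability, for every $z\in M_k(\bbC[\FT])$.
\end{theoremBC}

For the same model, a theorem of Nica~\cite{N} implies that the probability that a given $w\ne e$ has no fixed point tends to a positive limit.

\begin{lemma}\label{le:girth}
If $\lambda\prec\pi$ and $\rho_{X_n}\to\pi$ strongly for some transitive actions, then $\pi$ is a permutation limit. In particular, $\lambda$ is a permutation limit.
\end{lemma}

\begin{proof}
For a fixed transitive $X$ we have
\[
\ell^2_0(X\times Z_n)=\ell^2_0(X)\oplus\big(\ell^2(X)\otimes\ell^2_0(Z_n)\big).
\]
The second summand converges strongly, in probability, to $\ell^2(X)\otimes\lambda$, a multiple of $\lambda$. Since $\FT$ is not amenable, with probability tending to $1$ this summand has no invariant vectors, and so $X\times Z_n$ is transitive. By Nica's theorem we can therefore remove the fixed points of one given word, while keeping transitivity and keeping finitely many norms close to those in $\pi$. Words without fixed points on $X$ have none on $X\times Z_n$. It remains to repeat this for all words in a ball and to use a diagonal argument.
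\end{proof}

\subsection{An auxiliary algebra}

Let $\KK$ be the algebra of compact operators on $\ell^2(\FT)$, with matrix units $E_{g,h}$, and put $\TT=C^*_\lambda+\KK$. As $\FT$ is infinite, $C^*_\lambda\cap\KK=0$. All tensor products of $C^*$-algebras are minimal; our reference for these and for exactness is~\cite{BO}.

\begin{lemma}\label{le:T}
$\TT$ is exact and MF.
\end{lemma}

\begin{proof}
$\TT$ is contained in the algebra generated by $\lambda(\FT)$ and $\ell^\infty(\FT)$, which is nuclear \cite[Section 5.1]{BO}. Hence it is exact.

Take actions of large girth with $\rho_{X_n}\to\lambda$. They give an embedding $\varphi$ of $C^*_\lambda$ into $Q=\prod\LL(\ell^2_0(X_n))/\bigoplus\LL(\ell^2_0(X_n))$. Choose $x_n\in X_n$, let $p_n$ be the projection onto the span of $\delta_{x_n}-|X_n|^{-1}$, and let $p\in Q$ be the class of $(p_n)$. Then $p\varphi(\lambda(g))p=0$ for $g\ne e$. Therefore
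\[
\psi(E_{g,h})=\varphi(\lambda(g))\,p\,\varphi(\lambda(h))^*
\]
defines an embedding of $\KK$, and $\varphi(a)\psi(k)=\psi(ak)$ for $a\in C^*_\lambda$, $k\in\KK$. Thus $a+k\mapsto\varphi(a)+\psi(k)$ is a $*$-homomorphism on $\TT$. It is injective on the essential ideal $\KK$, and so it is injective.
\end{proof}

\section{Contractions and representations}\label{se:contr}

By a \emph{family} we mean a collection $T=(T_s)_{s\in\AA}$ of contractions on a Hilbert space $\HH\ne0$. It is \emph{strict} if $\|T_s\|<1$ for all $s$. Put $T_{s^{-1}}=T_s^*$ and, for a letter $t$, $D_t=(I-T_t^*T_t)^{1/2}$. For a reduced word $g=t_n\cdots t_1$ define
\[
T(g)=T_{t_n}\cdots T_{t_1},\qquad T(e)=I.
\]
Direct sums and tensor products of families are taken separately for each $s$. A representation $\sigma$ is identified with the family $(\sigma(s))_{s\in\AA}$.

The function $g\mapsto T(g)$ is positive definite~\cite{Bo}. We need an explicit dilation, which is an operator version of the deformation in~\cite{PS}; see also~\cite{Au} for related realizations. For a letter $t$, define $\lambda_T(t)$ on $\ell^2(\FT)\otimes\HH$ by
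\begin{equation}\label{eq:def}
\begin{aligned}
\delta_e\otimes x&\mapsto\delta_e\otimes T_tx+\delta_t\otimes D_tx,\\
\delta_{t^{-1}}\otimes x&\mapsto\delta_e\otimes D_{t^{-1}}x-\delta_t\otimes T_t^*x,\\
\delta_g\otimes x&\mapsto\delta_{tg}\otimes x\qquad(g\ne e,t^{-1}).
\end{aligned}
\end{equation}
The first two lines form the Julia operator of $T_t$, which is unitary. Hence $\lambda_T(t)$ is unitary, and one reads from~\eqref{eq:def} that $\lambda_T(t)^*=\lambda_T(t^{-1})$. We obtain a representation $\lambda_T$ of $\FT$. If $\HH=\bbC$ and all $T_s$ are equal to a number $\theta\in[-1,1]$, we write $\lambda_\theta$.

Clearly $\lambda_{T\oplus T'}=\lambda_T\oplus\lambda_{T'}$, the zero family gives a multiple of $\lambda$, and $\lambda_T(z)$ depends continuously on $T$ in the operator norm.

\begin{lemma}\label{le:props}
Let $T,T'$ be families and $\sigma$ a representation.

(i) The compression of $\lambda_T(g)$ to $\delta_e\otimes\HH$ is $T(g)$. If $T$ is strict, this subspace is cyclic.

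(ii) $\lambda\prec\lambda_T$. In particular, $\lambda_{T\oplus0}$ is weakly equivalent to $\lambda_T$.

(iii) $\lambda_T\otimes\sigma$ is unitarily equivalent to $\lambda_{T\otimes\sigma}$.

(iv) $\lambda_\sigma$ is the direct sum of $\sigma$ and a multiple of $\lambda$.

(v) If $T$ is strict, then $\lambda_{T\otimes T'}$ is contained in $\lambda_T\otimes\lambda_{T'}$.
\end{lemma}

\begin{proof}
(i) By induction on $|g|$, the vector $\lambda_T(g)(\delta_e\otimes x)-\delta_e\otimes T(g)x$ is supported on words that begin with the first letter of $g$. If $T$ is strict, the operators $D_t$ are invertible. The invariant subspace generated by $\delta_e\otimes\HH$ then contains each $\delta_t\otimes\HH$, and, by the last line of~\eqref{eq:def}, each $\delta_g\otimes\HH$.

(ii) The quotient map $\TT\otimes\LL(\HH)\to C^*_\lambda\otimes\LL(\HH)$ sends $\lambda_T(t)$ to $\lambda(t)\otimes I$.

(iii) By~\eqref{eq:def}, the unitary $\delta_g\otimes x\otimes y\mapsto\delta_g\otimes x\otimes\sigma(g)y$ carries $\lambda_{T\otimes\sigma}$ to $\lambda_T\otimes\sigma$.

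(iv) Here $D_t=0$, so $\delta_e\otimes\HH$ is invariant and carries $\sigma$. The remaining spaces $\delta_g\otimes\HH$ are permuted according to an action of $\FT$ on $\FT\setminus\{e\}$. The graph of this action is obtained from the Cayley tree by deleting $e$ and joining $s^{-1}$ to $s$ for each $s\in\AA$. It is a forest, so the action is free.

(v) Both representations have the compression $T(g)\otimes T'(g)$, and for the first one the corresponding subspace is cyclic.
\end{proof}

If the $T_s$ belong to a unital $C^*$-algebra $A$, then $\lambda_T(z)$ lies in the algebraic tensor product of $\TT$ and $A$. For a unital $*$-homomorphism $\Phi$ on $A$ we have $(\mathrm{id}\otimes\Phi)(\lambda_T(z))=\lambda_{\Phi(T)}(z)$.

\begin{lemma}\label{le:exact}
Let $T^{(n)}$ be families in unital $C^*$-algebras $A_n$, and let $T$ be their image in $Q=\prod A_n/\bigoplus A_n$. Then
$\limsup_n\|\lambda_{T^{(n)}}(z)\|=\|\lambda_T(z)\|$ for all $z\in\bbC[\FT]$.
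\end{lemma}

\begin{proof}
The left hand side is the norm of $(\lambda_{T^{(n)}}(z))_n$ in $(\TT\otimes\prod A_n)/(\TT\otimes\bigoplus A_n)$. Since $\TT$ is exact, this quotient is $\TT\otimes Q$.
\end{proof}

Both of our theorems rest on the following proposition. It shows that cutting a representation down slowly, and dilating it again by~\eqref{eq:def}, introduces only a controlled amount of new spectrum.

\begin{proposition}\label{pr:cut}
Let $\rho$ be a representation on $\HH$, and let $h_n$ be positive contractions on $\HH$ with $\|[h_n,\rho(s)]\|\to0$ for $s\in\AA$. Put $T^{(n)}_s=h_n\rho(s)h_n$, and let $z\in\bbC[\FT]$.

(i) $\limsup_n\|\lambda_{T^{(n)}}(z)\|\le\sup_{0\le\theta\le1}\|(\lambda_\theta\otimes\rho)(z)\|$.

(ii) If $\lambda\prec\rho$ and $\|h_nx-x\|\to0$ for all $x\in J_\rho$, then $\limsup_n\|\lambda_{T^{(n)}}(z)\|\le\|\rho(z)\|$.

(iii) If $h_n$ tends to a projection $p$ in the strong operator topology, then $\liminf_n\|\lambda_{T^{(n)}}(z)\|\ge\|\rho(z)p\|$.
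\end{proposition}

\begin{proof}
Let $A=C^*_\rho$, embedded by constant sequences into $Q=\prod\LL(\HH)/\bigoplus\LL(\HH)$. The class $h$ of $(h_n)$ commutes with $A$. Hence there is a unital $*$-homomorphism
\[
\Phi:C([0,1],A)\to Q,\qquad\Phi(f\otimes a)=f(h^2)a.
\]
It maps the family $S$ given by $S_s(\theta)=\theta\rho(s)$ to the class of $(T^{(n)})$. By Lemma~\ref{le:exact},
\[
\limsup_n\|\lambda_{T^{(n)}}(z)\|=\|\lambda_{\Phi(S)}(z)\|\le\|\lambda_S(z)\|=\sup_\theta\|\lambda_{\theta\rho}(z)\|,
\]
and (i) follows from Lemma~\ref{le:props}(iii).

Under the hypotheses of (ii), $\Phi$ vanishes on the functions $(1-\theta)x$ with $x\in J_\rho$. It therefore vanishes on the ideal $C_0([0,1),J_\rho)$ that they generate. This ideal is the kernel of the map
\[
C([0,1],A)\to A\oplus C([0,1],C^*_\lambda),\qquad f\mapsto(f(1),\ f\bmod J_\rho).
\]
So $\Phi$ factors through the range of this map, and
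\[
\|\lambda_{\Phi(S)}(z)\|\le\max\Big(\|\lambda_\rho(z)\|,\ \sup_\theta\|(\lambda_\theta\otimes\lambda)(z)\|\Big).
\]
By Lemma~\ref{le:props}(iv) and Fell's principle, the right hand side is $\|\rho(z)\|$.

In (iii), $p$ commutes with $\rho$, and $T^{(n)}(g)p\to\rho(g)p$ in the strong operator topology for every $g$. It remains to apply Lemma~\ref{le:props}(i).
\end{proof}

\section{Unitary limits}\label{se:unitary}

We can now characterize the unitary limits lying above the regular representation.

\begin{theorem}\label{th:unitary}
If $\lambda\prec\pi$, the following are equivalent:

(i) $\pi$ is a unitary limit;

(ii) the ideal $J_\pi$ is MF;

(iii) $\pi$ is a strong limit of representations $\lambda_T$, with $T$ finite dimensional.
\end{theorem}

\begin{proof}
By Lemma~\ref{le:MF}, (i) implies (ii). If $T$ acts on $\bbC^d$, then $C^*_{\lambda_T}\subset M_d(\TT)$ is MF by Lemma~\ref{le:T}. Hence $\lambda_T$ is a unitary limit, and (iii) implies (i).

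Assume (ii). Let $(h_n)$ be an approximate unit of $J_\pi$ which is quasicentral in $C^*_\pi$ \cite{Ar}, and put $T^{(n)}_s=h_n\pi(s)h_n\in J_\pi$. The sequence $h_n$ tends in the strong operator topology to the projection $p$ onto the closed span of $J_\pi\HH$. The restriction of $\pi$ to the range of $I-p$ is weakly contained in $\lambda$, so
\[
\|\pi(z)\|=\max(\|\pi(z)p\|,\|\lambda(z)\|).
\]
Proposition~\ref{pr:cut}(ii), (iii) and Lemma~\ref{le:props}(ii) now show that $\lambda_{T^{(n)}}\to\pi$ strongly.

It is thus enough to prove (iii) for $\lambda_T$, where $T$ is a family in $J_\pi$. The norm of $\lambda_T(z)$ does not depend on the unital $C^*$-algebra in which $J_\pi$ is embedded. Indeed, the unital subalgebra generated by $J_\pi$ is either its unitization or $J_\pi$ itself. In the second case the unitization is $J_\pi\oplus\bbC$, and the extra summand is harmless by Lemma~\ref{le:props}(ii). We may therefore embed $J_\pi$ into $\prod M_{d_n}/\bigoplus M_{d_n}$, lift $T$ to a sequence of finite dimensional families, and apply Lemma~\ref{le:exact} and~\eqref{eq:group}.
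\end{proof}

\begin{remark}
The representations in Theorem~\ref{th:unitary} are exactly the strong limits of \emph{asymptotically free} sequences, that is, of those whose normalized characters tend to $\tau$. For such a sequence $\tau$ is continuous on $C^*_\pi$, whence $\lambda\prec\pi$. In the other direction, one adds to $\rho_n$ sufficiently many copies of $\rho_{X_n}$, where $(X_n)$ has large girth and $\rho_{X_n}\to\lambda$.
\end{remark}

\section{Random permutations}\label{se:random}

Fix $m\ge2$ and a family $P$ of doubly stochastic $m\times m$ matrices, whose entries are rational with common denominator $q$. Then $P=1\oplus T$, where $T$ acts on the vectors in $\bbC^m$ with zero sum. We suppose that $T$ is strict.

For $N$ a multiple of $q$, let $X_N=\{1,\dots,m\}\times\{1,\dots,N\}$, and call the first coordinate the \emph{colour}. Independently for each $s\in\AA$, choose uniformly a permutation of $X_N$ which, for all $i,j$, takes exactly $NP_s(j,i)$ points of colour $i$ to points of colour $j$. This defines a random action, and we write $\rho_N=\rho_{X_N}$. Such models occur in Bowen's work on the $f$-invariant~\cite{Bw}. They are relatives of the stochastic block model, whose nonbacktracking spectrum is studied in~\cite{BLM}.

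Let $(a)_k=a(a-1)\cdots(a-k+1)$. Consider a partial injection of $X_N$ with $k_{ji}$ arrows from colour $i$ to colour $j$. The probability that the permutation attached to $s$ extends it is
\begin{equation}\label{eq:prob}
\frac{\prod_{i,j}(NP_s(j,i))_{k_{ji}}}{\prod_i(N)_{\sum_jk_{ji}}\ \prod_j(N)_{\sum_ik_{ji}}}.
\end{equation}
To see this, note that the permutation has the law of $UWU'$, with $W$ a fixed admissible permutation and $U,U'$ independent uniform colour preserving permutations. The numerator divided by the first product is the probability that $WU'$ sends the tail of each arrow into the right colour. The second product accounts for $U$.

Every $w\ne e$ is conjugate to $c^k$, where $c$ is cyclically reduced and not a proper power, and $k\ge1$. Define
\[
\mu(w)=\sum_{d\mid k}\Tr P(c^d)-1,\qquad\mu(e)=-1,
\]
and extend $\mu$ linearly to $\bbC[\FT]$. The next lemma adapts the counting method of~\cite{N}.

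\begin{lemma}\label{le:rational}
Let $y\in\bbC[\FT]$ be supported in $B_L$, $L\ge1$, and put $G_L(x)=\prod_{l=1}^L(1-lx)^{2rm}$. There is a polynomial $F$ of degree at most $(2rm+3)L$ such that $\Psi=F/G_L$ satisfies
\[
\frac1N\Ex\Tr\rho_N(y)=\Psi(1/N)\quad(N\ge L),\qquad\Psi(0)=m\tau(y),\qquad\Psi'(0)=\mu(y).
\]
\end{lemma}

\begin{proof}
For $y=e$ we have $\Psi(x)=m-x$. It remains to consider a cyclically reduced word $w\ne e$, for which $\Tr\rho_N(w)=\fix(w)-1$.

A fixed point of $w$ gives a closed path labelled by $w$. Classify these paths according to which of their vertices coincide and to the colours of the vertices. Each class is described by a connected coloured graph $\Delta$, in which the edges labelled by a given generator form a partial injection. Suppose $\Delta$ has $v_i$ vertices of colour $i$, $v$ vertices in all, and $b$ edges. As $w$ is cyclically reduced, all degrees are at least $2$, and so $v\le b\le L$.

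The contribution of $\Delta$ to $\Ex\fix(w)$ is $\prod_i(N)_{v_i}$ times $r$ factors of the form~\eqref{eq:prob}. With $x=1/N$, it equals $x^{b-v}$ times a polynomial of degree at most $v+b$, divided by $2rm$ products of the form $\prod_{l<k}(1-lx)$ with $k\le L$. This gives the stated form of $\Psi$, and also $\Psi(0)=0$.

At $x=0$ the contribution vanishes unless $b=v$. In that case $\Delta$ is a cycle around which the path winds, so it is the cycle of $c^d$ for a divisor $d$ of $k$. Its contribution at $x=0$ is the product of the entries of $P$ along its edges, and the sum over all colourings is $\Tr P(c^d)$. Hence $\Psi'(0)=\mu(w)$.
\end{proof}

The essential point is that the main part of $\mu$ is a relative character of $\lambda_T$.

\begin{lemma}\label{le:growth}
For every $z\in\bbC[\FT]$ we have $\limsup_{n}|\mu(z^n)|^{1/n}\le\|\lambda_T(z)\|$.
\end{lemma}

\begin{proof}
Write $\lambda'=\lambda\otimes I$ for the multiple of $\lambda$ on the space of $\lambda_T$. By~\eqref{eq:def}, $\lambda_T(y)-\lambda'(y)$ has finite rank for all $y\in\bbC[\FT]$. Denote its trace by $\chi(y)$. If $V$ is unitary and $V-I$ has finite rank, then $VYV^*-Y=[V-I,YV^*]$ has trace zero for every bounded $Y$. Taking $V=\lambda'(g)^*\lambda_T(g)$ and $Y=\lambda'(w)$, we get $\chi(gwg^{-1})=\chi(w)$.

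We claim that $\chi(w)=\Tr T(w)$ if $w\ne e$ is cyclically reduced. The diagonal blocks of $\lambda'(w)$ vanish. Those of $\lambda_T(w)$ are sums over closed paths in $\FT$ that follow the letters of $w$ along the transitions in~\eqref{eq:def}. Call a step \emph{outward} if it arrives at a word beginning with the letter just applied. After an outward step, all further steps along a reduced word are outward and increase the length. A closed path can be repeated indefinitely, since the powers of $w$ are reduced; so it has no outward step. Every other step either stays at $e$ or decreases the length. The only closed path is therefore the constant one at $e$, which proves the claim.

As $\Tr P(g)=1+\Tr T(g)$, it follows that
\[
\mu=\chi+\beta-\tau,
\]
where $\beta$ is supported on the set $\Pi$ of nontrivial proper powers and $0\le\beta(w)\le m|w|$. Put $R=\|\lambda_T(z)\|\ge\|\lambda(z)\|$. Then $|\tau(z^n)|\le R^n$, and a telescoping sum gives
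\[
|\chi(z^n)|\le nR^{n-1}\|\lambda_T(z)-\lambda'(z)\|_1.
\]

The term $\beta$ is treated as in~\cite{CGTH,MS}. Let $y_1,\dots,y_j\in\bbC[\FT]$ have nonnegative coefficients and support in $B_M$. We show that
\begin{equation}\label{eq:powers}
\sum_{w\in\Pi}(y_1\cdots y_j)(w)\le jM(j+1)^4|B_M|^4\prod_{i}\|\lambda(y_i)\|.
\end{equation}
A word $w$ contributing to the sum has a reduced form $ac^ka^{-1}$, with $2\le k\le jM$. A path from $e$ to $w$ with steps in $B_M$ passes, in this order, within distance $M$ of $a$, $ac$, $ac^2$ and $ac^k$. Cut $y_1\cdots y_j$ at the corresponding four times into products $Y_1,\dots,Y_5$. Then $(y_1\cdots y_j)(w)$ is at most the sum, over the four times and over $b_1,\dots,b_4\in B_M$, of
\[
Y_1(ab_1)\,Y_2(b_1^{-1}cb_2)\,Y_3(b_2^{-1}cb_3)\,Y_4(b_3^{-1}c^{k-2}b_4)\,Y_5(b_4^{-1}a^{-1}).
\]
Bound the fourth factor by $\|\lambda(Y_4)\|$, and sum over $a$ and over $c$ by the Cauchy--Schwarz inequality. Since $\|Y_i\|_2\le\|\lambda(Y_i)\|$, we obtain~\eqref{eq:powers}.

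Suppose $z$ is supported in $B_l$, and fix $p\ge1$. Let $y$ be obtained from $z^p$ by taking the absolute values of the coefficients. Haagerup's inequality~\cite{Ha} gives
\[
\|\lambda(y)\|\le(lp+1)^2\|y\|_2\le(lp+1)^2\|\lambda(z)\|^p.
\]
Write $z^n$ as a product of factors $z^p$ and one smaller power of $z$, and apply~\eqref{eq:powers}. This yields $\limsup_n|\beta(z^n)|^{1/n}\le(lp+1)^{2/p}\|\lambda(z)\|$, and we let $p\to\infty$.
\end{proof}

\begin{proposition}\label{pr:random}
For every $z\in\bbC[\FT]$, $\|\rho_N(z)\|\to\|\lambda_T(z)\|$ in probability.
\end{proposition}

\begin{proof}
We may suppose $z$ selfadjoint and supported in $B_l$, $l\ge1$. Put $R=\|\lambda_T(z)\|$ and $K=1+\sum|z(g)|$. Below, $C$ denotes constants depending only on $z$ and $P$. The upper bound follows the method of~\cite{CGTH}.

Let $f$ be a real polynomial of degree at most $D$, $D\ge1$, with $|f|\le1$ on $[-K,K]$. Apply Lemma~\ref{le:rational} to $y=f(z)$, with $L=lD$. Put $d=(2rm+3)L$ and $a=1/(4qd^2)$. On $[0,a]$ we have $1/2\le G_L\le1$. Moreover, $|F(1/N)|\le|\Psi(1/N)|\le m$ whenever $q\mid N$ and $1/N\le a$, and each point of $[0,a]$ is within $qa^2$ of such a point $1/N$. Markov's inequality states that
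\[
\max_{[0,a]}|F'|\le\frac{2d^2}{a}\max_{[0,a]}|F|.
\]
Hence $\max|F|\le m+\frac12\max|F|$, that is, $|F|\le2m$ on $[0,a]$. Applying Markov's inequality twice to $F$ and to $G_L$, we obtain $|\Psi'|\le CD^4$ and $|\Psi''|\le CD^8$ on $[0,a]$. Therefore
\begin{equation}\label{eq:master}
\begin{gathered}
|\mu(f(z))|\le CD^4,\\
\big|\Ex\Tr f(\rho_N(z))-mN\tau(f(z))-\mu(f(z))\big|\le\frac{CD^8}{N}.
\end{gathered}
\end{equation}
The second inequality is Taylor's formula if $N\ge1/a$. If $N<1/a$, its left hand side is at most $2mN+CD^4$, so it holds as well.

The coefficients of a smooth function in the Chebyshev basis of $[-K,K]$ decay faster than any power, with bounds given by its derivatives. By~\eqref{eq:master}, the map $f\mapsto\mu(f(z))$ thus extends to a compactly supported distribution $\nu$, and for every smooth $f$
\[
\Ex\Tr f(\rho_N(z))=mN\tau(f(\lambda(z)))+\nu(f)+O(1/N).
\]
By Lemma~\ref{le:growth}, the Fourier transform of $\nu$ has exponential type at most $R$. The Paley--Wiener--Schwartz theorem shows that $\nu$ is supported in $[-R,R]$, and this interval also contains the spectrum of $\lambda(z)$. Take $f\ge0$ vanishing near $[-R,R]$ and equal to $1$ outside $(-R-\epsilon,R+\epsilon)$. It follows that $\|\rho_N(z)\|\ge R+\epsilon$ has probability $O(1/N)$.

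For the lower bound, let $V:\bbC^m\to\ell^2(X_N)$ send $\delta_i$ to the normalized indicator of colour $i$. Fix a reduced word $g$ and two distinct points of $X_N$, and follow $g$ from both points. Consider the event that the two paths are injective, disjoint, and have prescribed colours. By~\eqref{eq:prob}, its probability tends to the product of the corresponding entries of $P$, and these limits add up to $1$. Computing first and second moments, we see that the proportion of points of colour $i$ sent by $g$ to colour $j$ tends in probability to $P(g)(j,i)$. In other words, on vectors with zero sum,
\[
V^*\rho_N(g)V\to T(g)\quad\text{in probability}.
\]
By Lemma~\ref{le:props}(i), for finitely many $y_i\in\bbC[\FT]$ and vectors $x_i$ with zero sum,
\[
\Big\|\sum_i\rho_N(y_i)Vx_i\Big\|\to\Big\|\sum_i\lambda_T(y_i)(\delta_e\otimes x_i)\Big\|.
\]
The vectors on the right are dense, since $T$ is strict. Applying this to $(y_i)$ and to $(zy_i)$ shows that $\|\rho_N(z)\|\ge R-\epsilon$ with probability tending to $1$.
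\end{proof}

\begin{corollary}\label{co:markov}
If $P=1\oplus T$ is any family of doubly stochastic matrices with $T$ strict, then $\lambda_T$ is a permutation limit.
\end{corollary}

\begin{proof}
Doubly stochastic matrices are convex combinations of permutation matrices, so by continuity we may assume $P$ rational. By Lemma~\ref{le:props}(i), the coefficients of $\lambda_T$ on a dense subspace decay exponentially. Some tensor power of $\lambda_T$ is then contained in a multiple of $\lambda$, and so $\lambda_T$ has no almost invariant vectors. Hence $\|\lambda_T(z_0)\|<1$ for $z_0=\frac12e+\frac1{4r}\sum_{s\in\AA}(s+s^{-1})$. By Proposition~\ref{pr:random}, the action on $X_N$ is transitive with probability tending to $1$. A diagonal choice and Lemma~\ref{le:girth} finish the proof.
\end{proof}

For $m=2$ we find that all the representations $\lambda_\theta$, $-1<\theta<1$, are permutation limits. These are the representations associated with Haagerup's functions $\theta^{|g|}$.

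\section{Absorbing representations}\label{se:main}

We call $\pi$ \emph{absorbing} if $\pi\otimes\sigma\prec\pi$ for every representation $\sigma$. By Fell's principle, we then have $\lambda\prec\pi$. The weak equivalence classes of absorbing representations correspond to the nonzero weak$^*$ closed invariant ideals of the Fourier--Stieltjes algebra, studied in~\cite{KLQ}.

A general family of contractions is far from being stochastic. The next lemma repairs this at the price of adding tensor powers, which an absorbing representation can afford.

\begin{lemma}\label{le:gauss}
For every strict finite dimensional family $T$ there is a permutation limit $\kappa$ such that
\[
\lambda_T\prec\kappa\prec\lambda_{T\oplus\overline T}\otimes\omega.
\]
\end{lemma}

\begin{proof}
Regard the space of $T$ as a real Euclidean space, with standard Gaussian measure $\gamma$. The complexification of $T$ is then $S=T\oplus\overline T$. On $L^2(\gamma)$ consider the Mehler operators
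\[
(M_sf)(x)=\int f(T_s^*x+D_sy)\,d\gamma(y).
\]
They preserve positivity, constants and integrals. In the Wiener chaos decomposition, $M_s=\bigoplus_{k\ge0}\Sym^k(S_s)$ \cite[Chapter 4]{J}. As $T$ is strict, $M_s$ is compact. Write $M=1\oplus M^0$, and put
\[
\kappa=\lambda_{M^0}=\bigoplus_{k\ge1}\lambda_{\Sym^k(S)}.
\]
The summand $k=1$ is $\lambda_S$, which contains $\lambda_T$. For $k\ge2$, the family $\Sym^k(S)$ is a direct summand of $S\otimes S^{\otimes(k-1)}$. By Lemma~\ref{le:props}(v), all the summands of $\kappa$ are thus weakly contained in $\lambda_S\otimes\omega$.

It remains to show that $\kappa$ is a permutation limit. Choose successively finer partitions into $2^n$ sets of equal measure, which together generate the $\sigma$-algebra modulo null sets. Let $\mathsf E_n$ be the corresponding conditional expectations. In the basis of normalized indicators, the compression of $M$ to the range of $\mathsf E_n$ is a family $1\oplus T'_n$ of doubly stochastic matrices. The family $T'_n$ is strict, being a compression of $M^0$. By compactness, $\mathsf E_nM_s\mathsf E_n\to M_s$ in norm, that is, $T'_n\oplus0\to M^0$. Hence $\lambda_{T'_n}\to\kappa$ strongly, and Corollary~\ref{co:markov} applies.
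\end{proof}

We have now all that is needed for the main result.

\begin{theorem}\label{th:main}
Every absorbing representation $\pi$ of\/ $\FT$ is a unitary limit. It is a permutation limit if and only if it is weakly equivalent to $\overline\pi$.
\end{theorem}

\begin{proof}
Let $\pi$ act on a separable space. By~\cite{Ar} there are positive finite rank contractions $h_n\ne0$, tending to $I$ in the strong operator topology, with $\|[h_n,\pi(s)]\|\to0$. After multiplying them by constants tending to $1$, we may assume $\|h_n\|<1$. Let $T^{(n)}$ be the restriction of the family $(h_n\pi(s)h_n)$ to the range of $h_n$. It is strict and finite dimensional, and the zero summand that we have dropped is irrelevant by Lemma~\ref{le:props}(ii). Since $\lambda_\theta\otimes\pi\prec\pi$, Proposition~\ref{pr:cut}(i) and (iii) give
\begin{equation}\label{eq:conv}
\lambda_{T^{(n)}}\to\pi\quad\text{strongly}.
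\end{equation}
By Theorem~\ref{th:unitary}, $\pi$ is a unitary limit.

Permutation representations are real, so a permutation limit is weakly equivalent to its conjugate. Suppose conversely that $\overline\pi\prec\pi$, and let $\kappa_n$ be the permutation limit given by Lemma~\ref{le:gauss} for $T^{(n)}$. By~\eqref{eq:conv},
\[
\liminf_n\|\kappa_n(z)\|\ge\|\pi(z)\|.
\]
By Lemma~\ref{le:props}(iii), $\kappa_n$ is weakly contained in the representation attached to the family $(T^{(n)}\oplus\overline{T^{(n)}})\otimes\omega$. Up to a zero summand, this family is $(k_n\rho(s)k_n)$, where
\[
\rho=(\pi\oplus\overline\pi)\otimes\omega,\qquad k_n=(h_n\oplus\overline{h_n})\otimes I.
\]
We have $\|[k_n,\rho(s)]\|=\|[h_n,\pi(s)]\|\to0$. Proposition~\ref{pr:cut}(i) then yields
\[
\limsup_n\|\kappa_n(z)\|\le\sup_\theta\|(\lambda_\theta\otimes(\pi\oplus\overline\pi)\otimes\omega)(z)\|\le\|\pi(z)\|,
\]
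because $\pi\oplus\overline\pi\prec\pi$ and $\pi$ is absorbing. Thus $\kappa_n\to\pi$ strongly, and $\pi$ is a permutation limit.
\end{proof}

Recall from~\cite{BG} that the norm of $C^*_{\ell^p}(\FT)$ is the supremum of the norms in those representations whose coefficients on some dense subspace belong to $\ell^p(\FT)$. This class of representations is closed under direct sums, under conjugation, and under tensor products with arbitrary representations. Theorem~\ref{th:main} therefore applies.

\begin{corollary}\label{co:lp}
For every $p\in[2,\infty]$ there is a sequence of transitive actions of\/ $\FT$ on finite sets $X_n$, of large girth, such that
\[
\lim_n\|\rho_{X_n}(z)\|=\|z\|_{M_k(C^*_{\ell^p}(\FT))}
\]
for all $k$ and all $z\in M_k(\bbC[\FT])$. In particular, $C^*_{\ell^p}(\FT)$ is MF, and hence stably finite.
\end{corollary}

\begin{remark}
We do not have a description of the permutation limits that are not absorbing. Some condition on tensor products is unavoidable, so Theorem~\ref{th:unitary} has no literal analogue for permutations. Let $\eta$ be the character with $\eta(s)=i$ for all $s\in\AA$. Then $\pi=\lambda\oplus\eta\oplus\overline\eta$ is a selfconjugate unitary limit. Suppose $\rho_{X_n}\to\pi$, and give $X_n$ the uniform probability measure. There are unit vectors $f_n\in L^2(X_n)$ with $\|sf_n-if_n\|\to0$ for $s\in\AA$. The functions $|f_n|$ are almost invariant and the actions have a uniform spectral gap, so $\||f_n|-1\|\to0$. We may thus assume $|f_n|=1$. Then $\|sf_n^2+f_n^2\|\to0$, which gives $\eta^2\prec\pi$, a contradiction.
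\end{remark}

\begin{remark}
Theorem~\ref{th:main} also holds for the free group on countably many generators. The restriction of an absorbing representation to the subgroup generated by the first $r$ generators is absorbing. One applies the theorem to these restrictions, lets the other generators act trivially, and takes a diagonal sequence.
\end{remark}

\section{Extensions and coverings}\label{se:appl}

The original purpose of~\cite{HT} was to prove that $\Ext(C^*_\lambda)$ is not a group. The same is true for all absorbing representations other than the universal one. For free groups this strengthens the failure of the local lifting property obtained in~\cite{RW}.

\begin{corollary}
If $\pi$ is absorbing and not weakly equivalent to $\omega$, then $\Ext(C^*_\pi)$ is not a group. This is the case for $C^*_{\ell^p}(\FT)$, $2\le p<\infty$.
\end{corollary}

\begin{proof}
A separable unital MF algebra whose semigroup $\Ext$ is a group is quasidiagonal \cite[Corollary 13.5]{Br}. By Theorem~\ref{th:main} it suffices to exclude quasidiagonality, which is done as in~\cite{RW}. A unital quasidiagonal algebra has an amenable trace. If $C^*_\pi$ has one, then $\pi\otimes\overline\pi$ weakly contains the trivial representation \cite[Theorem 6.2.7]{BO}. Since $\pi$ is absorbing, this would give $\omega\prec\pi\otimes\overline\pi\otimes\omega\prec\pi$.
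\end{proof}

The second application extends the description of limit points in~\cite{AW} from the adjacency operator to an arbitrary one. For a selfadjoint operator $Y$, let $\Lambda(Y)$ be the maximum of its spectrum.

\begin{corollary}\label{co:interval}
Let $z\in M_k(\bbC[\FT])$ be selfadjoint. The limits of $\Lambda(\rho_{X_n}(z))$ along sequences of transitive actions of large girth are exactly the points of the interval $[\Lambda(\lambda(z)),\Lambda(\omega(z))]$.
\end{corollary}

\begin{proof}
After adding a constant we may assume that $\omega(z)\ge0$, so that $\Lambda$ is the norm. Along a sequence of large girth the normalized characters tend to $\tau$. Hence every limit lies in the interval.

The representations $\lambda_\theta\otimes\omega$, $0\le\theta\le1$, are absorbing and weakly equivalent to their conjugates. By Theorem~\ref{th:main} they are permutation limits. The norm $\|(\lambda_\theta\otimes\omega)(z)\|$ is continuous in $\theta$. It equals $\|\lambda(z)\|$ for $\theta=0$ and, by Lemma~\ref{le:props}(iv), $\|\omega(z)\|$ for $\theta=1$.
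\end{proof}

In particular, let $G$ be a finite connected graph with $k$ vertices and fundamental group $\FT$. Its connected finite coverings correspond to the finite transitive actions. The new eigenvalues of a covering are those of $\rho_X(z)$, for a fixed $z\in M_k(\bbC[\FT])$ with nonnegative coefficients. By Corollary~\ref{co:interval}, the limits of the largest new eigenvalue along coverings of large girth fill the whole interval between the spectral radius of the universal covering tree and the Perron eigenvalue of $G$.

\end{document}
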